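\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remarks}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{Lipschitz rigidity of subspaces of $c_0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every subspace $X$ of $c_0$ with the metric approximation property is
determined by its Lipschitz structure: a Banach space Lipschitz
isomorphic to $X$ is linearly isomorphic to $X$. For arbitrary subspaces
we obtain the optimal form of a theorem of Godefroy, Kalton and Lancien:
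a space which is Lipschitz isomorphic with distortion $\lambda$ to a
subspace of $c_0$ embeds linearly into $c_0$ with distortion
$\lambda+\eps$. Both results need only a bi-Lipschitz bijection between
open subsets. Between subspaces of $c_0$ with the metric approximation
property, the Lipschitz distance equals the Banach-Mazur distance
whenever it is less than $2$.
\end{abstract}

\maketitle

\section{Introduction}

The metric structure of a separable Banach space does not always
determine its linear structure. Lipschitz isomorphic separable spaces
which are not linearly isomorphic are constructed in the recent preprint
[O], and according to [T] they can even be at Lipschitz distance one.
Most positive results rest on differentiation and require the
Radon-Nikod\'ym property (see [H-M], [B-L]). A notable exception is due
to Godefroy, Kalton and Lancien [G-K-L]. They proved that a space
Lipschitz isomorphic to a subspace $X$ of $c_0$ embeds linearly into
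$c_0$, and deduced that it is isomorphic to $X$ when $X=c_0$. This
deduction uses the classification of the $\mathcal L^\infty$ subspaces of
$c_0$ in [J-Z], and it does not identify the space for a general $X$.
Dutrieux [D] later showed that the class of quotients of $c_0$ whose duals
have the approximation property is also stable under Lipschitz
isomorphisms. On the other hand, Kalton [K2] found two subspaces of $c_0$
which are uniformly homeomorphic and not isomorphic. Accounts of the
subject can be found in [G-L-Z] and [Ba-L].

Our main result is that {\sl every} subspace of $c_0$ with the metric
approximation property is determined by its Lipschitz structure. This
applies to all $c_0$-sums of finite dimensional spaces, such as
$(\sum\ell_p^n)_{c_0}$, and to all subspaces of $c_0$ with a shrinking
or an unconditional finite dimensional decomposition. We do not know
whether the approximation hypothesis can be dropped.

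\medskip
The paper is arranged as follows. The two main theorems are stated in
section 2, where the first one is proved. It concerns arbitrary
subspaces, and says that the Lipschitz distance and the Banach-Mazur
distance from a Banach space to the class of subspaces of $c_0$ are equal
(Theorem \ref{embed}). From a Lipschitz isomorphism of distortion
$\lambda$, the arguments of [G-K-L] produce a linear embedding with
distortion of order $\lambda^3$. We keep their renorming, and remove the
losses from the two other steps, which are Gorelik's principle and the
linear embedding criterion.

Section 3 is linear. We show there that two subspaces of $c_0$ with the
metric approximation property are at the same Banach-Mazur distance as
their duals (Theorem \ref{predual}). The rigidity theorem (Theorem
\ref{rigid}) is thus reduced to finding an isomorphism between the duals,
and this is done in section 4. The Fr\'echet differentiability theorem of
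Lindenstrauss and Preiss [L-P] embeds one dual as a complemented subspace
of the other. We do not show that this embedding is onto. We prove
instead that the smaller dual contains a complemented $\ell_1$-sum of
copies of the missing summand, and therefore absorbs it. In section 5 we
show that the missing summand can be avoided when $\lambda<2$, which
leads to exact constants.

\medskip
{\sl Notation}: Banach spaces are real, subspaces are closed, and $B_X$
is the closed unit ball of $X$. A {\sl local $\lambda$-isomorphism} from
$X$ to $Y$ is a bijection $f:\Omega\to\Omega'$ between non empty open
sets $\Omega\subset X$ and $\Omega'\subset Y$ such that
$\Lip(f)\Lip(f^{-1})\le\lambda$. Here $X\ne\{0\}$, so that
$\lambda\geq1$. We always write $g=f^{-1}$ and multiply $f$ by a scalar
so that
\[
\Lip(f)\le\lambda,\qquad \Lip(g)\le1.
\]
The Lipschitz distance $d_L(X,Y)$ is the infimum of such $\lambda$ when
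$\Omega=X$ and $\Omega'=Y$. The Banach-Mazur distance is denoted by
$d_{BM}$. We abbreviate the (metric) approximation property to AP (MAP).

\section{MAIN RESULTS. THE OPTIMAL EMBEDDING CONSTANT}

The following statements strengthen Theorems 2.1 and 2.2 of [G-K-L]
respectively.

\begin{Thm}\label{embed}
Let $X$ be a subspace of $c_0$ and $Y$ a Banach space. If there is a
local $\lambda$-isomorphism from $X$ to $Y$, then for every $\eps>0$
there is a subspace $Y_1$ of $c_0$ with $d_{BM}(Y,Y_1)\le\lambda+\eps$.
\end{Thm}

\begin{Thm}\label{rigid}
Let $X$ be a subspace of $c_0$ with the metric approximation property
(equivalently, such that $X^*$ has the approximation property). Then
every Banach space $Y$ which is Lipschitz isomorphic to $X$ is linearly
isomorphic to $X$. More precisely, if there is a local
$\lambda$-isomorphism from $X$ to $Y$, then
$d_{BM}(X,Y)\le C\lambda^{17}$, where $C$ is an absolute constant.
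\end{Thm}

Since linear isomorphisms are Lipschitz, Theorem \ref{embed} gives, for
every $Y$,
\[
\inf_{X\subset c_0}d_{L}(Y,X)=\inf_{X\subset c_0}d_{BM}(Y,X).
\]
We have not tried to optimize the exponent in Theorem \ref{rigid}.

We start with a linear criterion for embedding into $c_0$. It involves
two norms at the same time, which avoids the cost of passing from one to
the other.

\begin{Prop}\label{criterion}
Let $Y$ be a separable Banach space and $\varphi$ a norm on $Y^*$ with
$\|y^*\|\le\varphi(y^*)\le\lambda\|y^*\|$. Assume that
\begin{equation}\label{kk}
\liminf_n\big(\varphi(y^*+y_n^*)-\|y_n^*\|\big)\ge\varphi(y^*)
\end{equation}
for every $y^*\in Y^*$ and every weak$^*$ null sequence $(y_n^*)$. Then
for every $\eps>0$ there is an operator $J:Y\to c_0$ with
$\|Jy\|\le\|y\|\le(\lambda+\eps)\|Jy\|$ for all $y\in Y$.
\end{Prop}

\begin{proof}
Let $|\cdot|_w$ be a norm on $Y^*$ which induces the weak$^*$ topology on
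bounded sets, and put $\eps_n=2^{-n-2}\eps$ for $n\ge0$. By \eqref{kk},
for $n\ge1$ each $s\in B_{Y^*}$ has a weak$^*$ compact neighbourhood
$W_n(s)$ in $B_{Y^*}$ such that every $t\in W_n(s)$ satisfies
$|t-s|_w\le2^{-n}\eps_n$ and
\begin{equation}\label{step}
\|t-s\|\le\varphi(t)-\varphi(s)+\eps_n.
\end{equation}
Put $S_0=\{0\}$ and $W_0(0)=B_{Y^*}$, and note that \eqref{step} holds in
this case too. Suppose that a finite set $S_n\subset B_{Y^*}$ has been
defined. For $s\in S_n$ choose, by compactness, a finite set
$C_n(s)\subset W_n(s)$ such that
\[
W_n(s)\subset\bigcup_{t\in C_n(s)}W_{n+1}(t),
\]
and let $S_{n+1}=\bigcup_{s\in S_n}C_n(s)$. Consider the functionals
\[
\frac{t-s}{\|t-s\|+\eps_n},\qquad n\ge0,\ s\in S_n,\ t\in C_n(s).
\]
They belong to $B_{Y^*}$, there are finitely many of them for each $n$,
and for $n\geq1$ their $|\cdot|_w$-norm is at most $2^{-n}$. So they form
a weak$^*$ null sequence and define an operator $J:Y\to c_0$ with
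$\|J\|\le1$.

Let $y^*\in B_{Y^*}$. Starting from $s_0=0$, choose
$s_{n+1}\in C_n(s_n)$ in such a way that $y^*\in W_n(s_n)$ for all $n$.
Then $s_n\to y^*$ weak$^*$, and \eqref{step} gives
\[
|y^*(y)|\le\sum_{n\ge0}\big(\|s_{n+1}-s_n\|+\eps_n\big)\|Jy\|
\le\Big(\lambda+2\sum_{n\ge0}\eps_n\Big)\|Jy\|=(\lambda+\eps)\|Jy\|.
\]
It remains to take the supremum over $y^*$.
\end{proof}

Taking $\varphi=c^{-1}\|\cdot\|$, we see in passing that the bound
$1/c^2$ in ([G-K-L], Theorem 2.4) can be replaced by $1/c$.

For $k\in\N$ let $\mathcal C_k$ be the convex set of finitely supported
sequences $\chi:\N\to[0,1]$ which are equal to $1$ on $\{1,\dots,k\}$.
These act on $\ell_\infty$ by multiplication. They need not leave a
subspace $X$ of $c_0$ invariant, but the next lemma provides a non linear
substitute. We regard $X^{**}$ as a subspace of $\ell_\infty$.

\begin{Lem}\label{cut}
Let $X$ be a subspace of $c_0$, $k\in\N$ and $\delta>0$.

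\noindent (i) For every $u\in X^{**}$ there are $x\in X$ and
$\chi\in\mathcal C_k$ with $\|x-\chi u\|<\delta$.

\noindent (ii) There is a continuous map $\sigma$ from $B_X$ into a
finite dimensional subspace of $X$ such that, for every $u\in B_X$, one
has $\|\sigma(u)-\chi u\|\le\delta$ for some $\chi\in\mathcal C_k$.
\end{Lem}

\begin{proof}
(i) Take a bounded sequence $(x_n)$ in $X$ which converges to $u$
coordinatewise. The sequence $(x_n-\mathbf 1_{[1,n]}u)_{n\ge k}$ is
weakly null in $c_0$, so one of its convex combinations has norm less
than $\delta$.

(ii) The sets $\{u\in B_{X^{**}}:\|x-\chi u\|<\delta\}$, with $x\in X$
and $\chi\in\mathcal C_k$, are relatively weak$^*$ open, and they cover
$B_{X^{**}}$ by (i). Take a finite subcover, given by pairs
$(x_j,\chi_j)$, and a weak$^*$ continuous partition of unity $(\theta_j)$
subordinate to it. Then $\sigma(u)=\sum_j\theta_j(u)x_j$ works, with
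$\chi=\sum_j\theta_j(u)\chi_j$.
\end{proof}

The norm $\varphi$ below, and the use of an almost extremal pair of
points, come from [G-K-L]. The fixed point argument is a form of
Gorelik's principle ([G], [J-L-S]). It was observed in ([G-K-L],
Proposition 3.2) that this principle loses no constant in $c_0$ itself.
Lemma \ref{cut} extends that observation to all subspaces.

\begin{proof}[Proof of Theorem \ref{embed}]
The space $Y$ is separable, since $\Omega'$ is. After restricting $f$ we
may assume that $\Omega$ is an open ball. Put
$\varphi(y^*)=\Lip(y^*\circ f)$. Then
$\|y^*\|\le\varphi(y^*)\le\lambda\|y^*\|$, and it is enough to check
\eqref{kk}. Fix $y^*$, a weak$^*$ null sequence $(y_n^*)$, and
$0<\delta<1$.

There are $x_0\in\Omega$, $r>0$ and a unit vector $e$ such that
$x_0\pm re\in\Omega$ and
\[
y^*\big(f(x_0+re)-f(x_0-re)\big)\ge2r(\varphi(y^*)-\delta).
\]
By subdividing this segment we can make $r$ as small as we wish, while
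$x_0$ stays in a fixed compact subset of $\Omega$. Replacing $f$ by
$x\mapsto r^{-1}(f(x_0+rx)-f(x_0))$ does not change $\varphi$. So we may
assume that $f(0)=0$, $2B_X\subset\Omega$,
$(2\lambda+1)B_Y\subset\Omega'$ and
\begin{equation}\label{extremal}
y^*\big(f(e)-f(-e)\big)\ge2\varphi(y^*)-2\delta.
\end{equation}

Choose $k$ such that $|e(i)|\le\delta$ for $i>k$. Let $\sigma:B_X\to E$
be given by Lemma \ref{cut}, with $E\subset X$ finite dimensional. Its
values lie in $2B_E$. Pick $y_n\in B_Y$ with
$y_n^*(y_n)\ge\|y_n^*\|-\delta$. For $a\in2B_E$ the vector
\[
u_n(a)=g(f(a)+y_n)-a
\]
belongs to $B_X$. By Brouwer's theorem there is $a_n\in2B_E$ such that
$a_n=-\sigma(u_n(a_n))$. Then
\[
w_n:=g(f(a_n)+y_n)=u_n(a_n)-\sigma(u_n(a_n))
\]
is within $\delta$ of a vector of $B_{c_0}$ whose first $k$ coordinates
vanish. Hence $\|w_n\pm e\|\le1+2\delta$. In particular
$y^*(f(e)-f(w_n))\le(1+2\delta)\varphi(y^*)$, and by \eqref{extremal}
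\[
y^*\big(f(w_n)-f(-e)\big)\ge(1-2\delta)\varphi(y^*)-2\delta.
\]
Moreover $f(w_n)=f(a_n)+y_n$, and $(y_n^*)$ tends to $0$ uniformly on the
compact set $f(2B_E)\cup\{f(-e)\}$. Thus
\[
y_n^*\big(f(w_n)-f(-e)\big)\ge\|y_n^*\|-\delta-o(1).
\]
Adding these two inequalities we obtain
\[
(1+2\delta)\varphi(y^*+y_n^*)\ge(1-2\delta)\varphi(y^*)+\|y_n^*\|
-3\delta-o(1).
\]
Since $(y_n^*)$ is bounded and $\delta$ is arbitrary, \eqref{kk} follows.
\end{proof}

\section{LINEAR RESULTS}

We recall some standard facts. A separable dual $X^*$ with the AP has the
MAP. In that case $X$ has the MAP, and there is a bounded sequence of
finite rank operators on $X$ whose adjoints converge strongly to the
identity (see [L-T], section 1.e, and [C]). Conversely, if a subspace of
$c_0$ has the MAP, then so does its dual ([G-S]; see also [H-W-W],
section III.2). This is the equivalence mentioned in Theorem \ref{rigid}.

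The main result of this section is the following.

\begin{Thm}\label{predual}
If $X$ and $Y$ are subspaces of $c_0$ with the MAP, then
$d_{BM}(X,Y)=d_{BM}(X^*,Y^*)$.
\end{Thm}

The first step is a known type of argument (compare [J-Z], [K-W] and
[H-W-W], Chapter VI). We give the proof since we need the constant.

\begin{Lem}\label{factor}
Let $X$ be a subspace of $c_0$ with the MAP and $\eps>0$. There are a
space $Z=(\sum G_n)_{c_0}$ with $\dim G_n<\infty$, and operators
$J:X\to Z$ and $Q:Z\to X$, such that $QJ=I$, $\|J\|\le1$ and
$\|Q\|\le1+\eps$.
\end{Lem}

\begin{proof}
Let $(L_n)$ be a bounded sequence of finite rank operators on $X$ with
$L_n^*\to I$ strongly. The operators $x\mapsto L_nx-\mathbf1_{[1,n]}x$
from $X$ to $c_0$ have finite rank, and their adjoints tend strongly to
$0$. They are therefore weakly null in the space of compact operators
([K1]; this is dominated convergence in
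$C(B_{X^{**}}\times B_{\ell_1})$). By Mazur's theorem, for all $k$ and
$\eta>0$ there are a finite rank operator $P$ on $X$ and
$\chi\in\mathcal C_k$ with $\|Px-\chi x\|\le\eta\|x\|$ on $X$.

Put $P_0=0$ and $\chi_0=0$. Choose inductively such pairs $(P_n,\chi_n)$,
with $\eta=4^{-n-2}\eps$ and with $\chi_n=1$ on
$\{1,\dots,n\}\cup\supp\chi_{n-1}$. The sequences $h_n=\chi_n-\chi_{n-1}$
are non negative, vanish on $\{1,\dots,n-1\}$, and have sum $1$. The
finite rank operators $D_nx=(P_n-P_{n-1})x-h_nx$ satisfy
$\|D_n\|\le4^{-n}\eps$. Consider the seminorms
\[
|x|_n=\max\big(\|\mathbf1_{\supp h_n}x\|,\ 2^n\eps^{-1}\|D_nx\|\big)
\]
on $X$, and let $G_n$ be the associated finite dimensional normed spaces.
We have $|x|_n\le\|x\|$ and $|x|_n\to0$, so $Jx=(x,x,\dots)$ defines a
contraction from $X$ to $Z$. For a finite sequence $(x_n)$ in $X$,
\[
\Big\|\sum_n(P_n-P_{n-1})x_n\Big\|
\le\Big\|\sum_nh_nx_n\Big\|+\sum_n\|D_nx_n\|\le(1+\eps)\max_n|x_n|_n.
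\]
Thus $Q((x_n))=\sum_n(P_n-P_{n-1})x_n$ is well defined on $Z$, has norm
at most $1+\eps$, and satisfies $QJx=\lim P_nx=x$.
\end{proof}

The second step makes operators on $Z^*$ weak$^*$ continuous by damping
their matrices. These matrices are almost triangular, and for this reason
the damping almost preserves products.

\begin{Lem}\label{damp}
Let $Z=(\sum G_n)_{c_0}$ with $\dim G_n<\infty$. Let $u,v$ be operators
on $Z^*$ such that $uv$ and $vu$ are weak$^*$ continuous, and let
$\eta>0$. There are weak$^*$ continuous operators $\tilde u,\tilde v$ on
$Z^*$ with
\[
\|\tilde u\|\le\|u\|,\quad\|\tilde v\|\le\|v\|,\quad
\|\tilde u\tilde v-uv\|\le\eta,\quad\|\tilde v\tilde u-vu\|\le\eta.
\]
\end{Lem}

\begin{proof}
An operator $w$ on $Z^*=(\sum G_n^*)_{\ell_1}$ has a matrix with entries
$w_{ij}:G_j^*\to G_i^*$. Its norm is the supremum of
$\sum_i\|w_{ij}h\|$ over all $j$ and all $h\in B_{G_j^*}$. It is weak$^*$
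continuous if and only if $\lim_j\|w_{ij}\|=0$ for every $i$.

Fix $0<\delta<1$ and let $\pi_n$ be the projection of $Z^*$ onto the
first $n$ summands. We can choose $n_1<n_2<\cdots$ such that
\begin{align*}
\|(I-\pi_{n_{k+1}})w\pi_{n_k}\|&\le\delta\quad\text{for }w\in\{u,v\},\\
\|\pi_{n_k}w(I-\pi_{n_{k+1}})\|&\le\delta\quad\text{for }w\in\{uv,vu\}.
\end{align*}
After grouping the summands accordingly we have, for $h\in B_{G_j^*}$,
\begin{align}
\sum_{i>j+1}\|w_{ij}h\|&\le\delta\quad\text{for }w\in\{u,v\},
\label{lower}\\
\sum_{i<j-1}\|w_{ij}h\|&\le\delta\quad\text{for }w\in\{uv,vu\}.
\label{upper}
\end{align}
Put $\mu_{ij}=(1-\delta)^{(j-i)^+}$, and let $\Phi(w)$ be the operator
with matrix $(\mu_{ij}w_{ij})$. Then $\|\Phi(w)\|\le\|w\|$, and $\Phi(w)$
is weak$^*$ continuous for every $w$. By \eqref{upper},
\[
\|\Phi(uv)-uv\|\le\delta\|uv\|+\delta.
\]
If $i\le k+1$ and $k\le j+1$, then
$0\le(k-i)^++(j-k)^+-(j-i)^+\le2$, and so
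$|\mu_{ik}\mu_{kj}-\mu_{ij}|\le2\delta$. Using \eqref{lower} for the
other pairs $(i,k)$, we get for $h\in B_{G_j^*}$
\begin{align*}
\|\Phi(u)\Phi(v)h-\Phi(uv)h\|
&\le\sum_{i,k}|\mu_{ik}\mu_{kj}-\mu_{ij}|\,\|u_{ik}v_{kj}h\|\\
&\le2\delta\|u\|\|v\|+\delta\|u\|+\delta\|v\|.
\end{align*}
The same estimates hold with $u$ and $v$ exchanged. So
$\tilde u=\Phi(u)$ and $\tilde v=\Phi(v)$ work if $\delta$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{predual}]
Clearly $d_{BM}(X^*,Y^*)\le d_{BM}(X,Y)$. Conversely, let $T:Y^*\to X^*$
be an isomorphism and let $\eps>0$. Lemma \ref{factor} provides operators
$J_X,Q_X$ and $J_Y,Q_Y$. Passing to an $\ell_\infty$-sum, we may use the
same space $Z$ for $X$ and for $Y$. Put
\[
u=Q_X^*TJ_Y^*,\qquad v=Q_Y^*T^{-1}J_X^*.
\]
Then $uv=Q_X^*J_X^*$ and $vu=Q_Y^*J_Y^*$ are weak$^*$ continuous. Let
$\tilde u,\tilde v$ be given by Lemma \ref{damp}, and define weak$^*$
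continuous operators by
\[
\tilde T=J_X^*\tilde uQ_Y^*:Y^*\to X^*,\qquad
\tilde S=J_Y^*\tilde vQ_X^*:X^*\to Y^*.
\]
We have $\|\tilde T\|\|\tilde S\|\le(1+\eps)^2\|T\|\|T^{-1}\|$. As
$\eta\to0$,
\[
\tilde T\tilde S=J_X^*\tilde u(vu)\tilde vQ_X^*
=J_X^*(\tilde u\tilde v)^2Q_X^*+O(\eta)
=J_X^*(uv)^2Q_X^*+O(\eta)=I+O(\eta),
\]
and likewise $\tilde S\tilde T=I+O(\eta)$. For small $\eta$, the operator
$\tilde T$ is therefore the adjoint of an isomorphism from $X$ onto $Y$
with distortion at most $(1+\eps)^3\|T\|\|T^{-1}\|$.
\end{proof}

We need one more linear tool. Let $Y$ be a subspace of $c_0$ with the
MAP. Apply Lemma \ref{factor} with $\eps=1$, and insert the coordinate
projections of $Z$ between $Q$ and $J$. This gives finite rank operators
$\Delta_n=\Delta_n^Y$ on $Y$ such that, with convergence in norm,
\begin{equation}\label{partition}
\sum_n\Delta_ny=y,\qquad\sum_n\Delta_n^*y^*=y^*,\qquad
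\sum_n\|\Delta_n^*y^*\|\le2\|y^*\|.
\end{equation}

\begin{Def}
Let $F$ and $H$ be finite dimensional normed spaces. An operator
$M:F\to H$ is {\sl remote} (with respect to $Y$) if $M=\lim U_jV_j$,
where $V_j:F\to Y^*$ and $U_j:Y^*\to H$ are contractions and $V_jx\to0$
weak$^*$ for every $x\in F$. We denote by $\mathcal R(F,H)$ the convex
hull of the remote operators. It contains $0$.
\end{Def}

Countably many such operators can be factored through $Y^*$ at once.

\begin{Lem}\label{hump}
Let $Y$ be a subspace of $c_0$ with the MAP, let
$M_k\in\mathcal R(F_k,H_k)$ for $k\in\N$, and let $\delta>0$. There are
operators $V:(\sum F_k)_{\ell_1}\to Y^*$ and
$U:Y^*\to(\sum H_k)_{\ell_1}$ such that $\|V\|\le1$, $\|U\|\le2$ and
$\|UV-\bigoplus_kM_k\|\le3\delta$.
\end{Lem}

\begin{proof}
Write $M_k=\sum_ip_{ki}M_{ki}$ as a convex combination of remote
operators. Then $\bigoplus_kM_k$ is obtained from
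$\bigoplus_{k,i}M_{ki}$ by composing with the contractions
$(x_k)\mapsto(p_{ki}x_k)$ and $(h_{ki})\mapsto(\sum_ih_{ki})$. So we may
assume that each $M_k$ is remote.

We choose inductively contractions $U_k,V_k$ and integers
$0=n_0<n_1<\cdots$ such that $\|U_kV_k-M_k\|\le\delta$ and
\[
\sum_{n\le n_{k-1}}\|\Delta_n^*V_kx\|+\sum_{n>n_k}\|\Delta_n^*V_kx\|
\le\delta\|x\|\qquad(x\in F_k).
\]
The first sum is made small by the choice of $(U_k,V_k)$, since the
$\Delta_n$ have finite rank. The second one is then made small by the
choice of $n_k$. Put
\[
V((x_k))=\sum_kV_kx_k,\qquad
Uy^*=\Big(U_k\sum_{n_{k-1}<n\le n_k}\Delta_n^*y^*\Big)_k.
\]
Then $\|V\|\le1$, and $\|U\|\le2$ by \eqref{partition}. If
$x\in B_{F_k}$, the $k$-th coordinate of $UVx$ is within $2\delta$ of
$M_kx$, and the norms of the other coordinates add up to at most
$\delta$. Since the domain is an $\ell_1$-sum, the lemma follows.
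\end{proof}

\section{LIPSCHITZ RIGIDITY}

We first recall what we need from [L-P]. Let $\Gamma(X)$ be the space of
continuous maps $\gamma:[0,1]^\N\to X$ with continuous partial
derivatives $D_j\gamma$. It is a Fr\'echet space for the topology of
uniform convergence of $\gamma$ and of each $D_j\gamma$. The cube
$[0,1]^\N$ carries the product Lebesgue measure.

\begin{Thm}[{[L-P], Theorem 4.8}]\label{LP}
Let $\phi$ be a real valued Lipschitz function on a subspace $X$ of
$c_0$. For all $\gamma$ in a residual subset of $\Gamma(X)$, the function
$\phi$ is Fr\'echet differentiable at $\gamma(t)$ for almost every $t$.
\end{Thm}

Let $X$ be any subspace of $c_0$ and $f:\Omega\to\Omega'$ a local
$\lambda$-isomorphism from $X$ to a Banach space $Y$. We call
$x\in\Omega$ a {\sl good point} if $y^*\circ f$ is Fr\'echet
differentiable at $x$ for every $y^*\in Y^*$. At such a point,
\[
T_xy^*=(y^*\circ f)'(x)
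\]
defines an operator $T_x:Y^*\to X^*$ with $\|T_x\|\le\lambda$. It need
not be weak$^*$ continuous.

By Theorem \ref{embed}, $Y^*$ is separable. Since
$\Lip(y^*\circ f)\le\lambda\|y^*\|$, it is enough to check
differentiability for $y^*$ in a countable dense set. Each $y^*\circ f$
has a Lipschitz extension to $X$, and the maps $\gamma$ with range in
$\Omega$ form a non empty open subset of $\Gamma(X)$. By Theorem
\ref{LP}, for residually many $\gamma$ in this open set, $\gamma(t)$ is
good for almost every $t$. In particular good points exist.

Fix a good point. After translations we assume that it is $0$ and that
$f(0)=0$, and we write $T=T_0$. For $t>0$ put
\[
f_t(x)=t^{-1}f(tx),\qquad g_t(y)=t^{-1}g(ty).
\]
These maps are inverse to each other and have the same Lipschitz
constants as $f$ and $g$. Their domains contain any given bounded set
when $t$ is small. For each $y^*\in Y^*$,
\begin{equation}\label{blow}
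y^*\circ f_t\longrightarrow Ty^*\quad
\text{uniformly on bounded sets as }t\to0.
\end{equation}

\begin{Prop}\label{left}
There is an operator $S:X^*\to Y^*$ with $\|S\|\le1$ and $ST=I$.
\end{Prop}

\begin{proof}
By a theorem of Lindenstrauss ([Li]; see [B-L], Chapter 7), there is a
linear projection $\mathcal P$ of norm one from the space of Lipschitz
functions on $Y$ vanishing at $0$ onto $Y^*$. Let $\mathcal U$ be a free
ultrafilter on $\N$ and put
\[
Sx^*=\mathcal P\big(\lim_{\mathcal U}x^*\circ g_{1/n}\big),
\]
where the limit is pointwise. Then $S$ is linear and $\|S\|\le1$.
Applying \eqref{blow} at the points $g_t(y)$, which stay bounded, we get
$(Ty^*)(g_t(y))\to y^*(y)$. Hence $STy^*=\mathcal Py^*=y^*$.
\end{proof}

This argument linearizes the identity $f\circ g=\mathrm{id}$. The next
lemma uses $g\circ f=\mathrm{id}$ to control the part of $X^*$ which $T$
misses. The idea of turning a Lipschitz factorization into an average of
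linear ones appears in [J-M-S].

\begin{Lem}\label{key}
Assume that $X$ and $Y$ are both subspaces of $c_0$ with the MAP. Let
$F\subset X^*$ and $H$ be finite dimensional, and let $K:X^*\to H$ be an
operator with $\|K\|\le1$ and $KT=0$. Then
$K|_F\in8\lambda\,\mathcal R(F,H)$.
\end{Lem}

\begin{proof}
Put $P_m=\sum_{n\le m}\Delta_n^X$ and $R_m=\sum_{n\le m}\Delta_n^Y$. By
\eqref{partition}, the operators $P_m$, $R_m$ and $I-R_m$ have norm at
most $2$. Let $\mathcal S_m$ be the closure of the set of operators
\[
\tfrac12\,U(I-R_k^*)V,
\]
where $k\ge m$, and $V:F\to Y^*$ and $U:Y^*\to H$ are contractions. The
sets $\mathcal S_m$ form a decreasing sequence of compact subsets of the
finite dimensional space $L(F,H)$. Since $R_k\to I$ strongly on $Y$,
every element of $\bigcap_m\mathcal S_m$ is remote. By Carath\'eodory's
theorem and compactness, each set $\conv\mathcal S_m$ is compact and
$\bigcap_m\conv\mathcal S_m=\conv\bigcap_m\mathcal S_m$. It is therefore
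enough to fix $m$ and to approximate $K|_F$ by elements of
$8\lambda\conv\mathcal S_m$.

Let $\delta>0$. Choose $P=P_l$ such that
\begin{equation}\label{choiceP}
\|P^*x^*-x^*\|\le\delta\|x^*\|\qquad(x^*\in F+TR_m^*Y^*).
\end{equation}
Put $E=PX$, and fix a smooth probability density $\theta$ on $E$
supported in $B_E$. We claim that there are operators $A(h):E\to Y$ and
$B(h):F\to Y^*$, depending continuously on $h\in B_E$, with
$\|A(h)\|\le\lambda$ and $\|B(h)\|\le2$, such that for all $e\in B_E$
\begin{align}
|\langle y^*,A(h)e\rangle-\langle Ty^*,e\rangle|&\le\delta\|y^*\|
&&(y^*\in R_m^*Y^*,\ h\in B_E),\label{first}\\
\Big|\int\langle B(h)x^*,A(h)e\rangle\,\theta(h)\,dh-x^*(e)\Big|
&\le\delta\|x^*\|&&(x^*\in F).\label{second}
\end{align}

To see this, choose $0<r<1$ such that
$(\lambda+2)r\int|\partial_e\theta|\le\delta$ for all $e\in B_E$. Let
$\rho$ be a smooth probability density on $E$ supported in $rB_E$. For
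small $t$, the map $u=(f_t|_E)*\rho$ is defined, smooth and
$\lambda$-Lipschitz on $2B_E$, and $\|u-f_t\|\le\lambda r$ there. Put
$A(h)=u'(h)$. We have
\[
\langle y^*,A(h)e\rangle=\int y^*(f_t(h-z))\,\partial_e\rho(z)\,dz,
\]
and by \eqref{blow} this tends to $\langle Ty^*,e\rangle$ as $t\to0$,
uniformly in $h,e\in B_E$. As $R_m^*Y^*$ is finite dimensional, we can
fix $t$ such that \eqref{first} holds and $g_t$ is defined on
$(4\lambda+2)B_Y$.

Next choose $k$ such that $\|R_ku(h)-u(h)\|\le r$ on the compact set
$B_E$. Let $q:X\to F^*$ be the canonical contraction. Let $\psi_0$ be the
convolution of $q\circ g_t$, on the finite dimensional space $R_kY$, with
a smooth probability density supported in the ball of radius $r$. Then
$\psi=\psi_0\circ R_k$ is smooth near $u(B_E)$, and its derivative has
norm at most $2$. Put $B(h)=\psi'(u(h))^*$. Since $g_t(f_t(h))=h$,
\[
\|\psi(u(h))-qh\|\le r+\|R_ku(h)-f_t(h)\|\le(\lambda+2)r
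\qquad(h\in B_E).
\]
Integration by parts gives
\[
\Big\|\int\partial_e(\psi\circ u-q)\,\theta\Big\|
=\Big\|\int(\psi\circ u-q)\,\partial_e\theta\Big\|\le\delta.
\]
By the chain rule this is \eqref{second}, and the claim is proved.

Now put $W(h)=(A(h)P)^*:Y^*\to X^*$, so that $\|W(h)\|\le2\lambda$. Let
$x^*\in B_F$. By \eqref{second} and \eqref{choiceP},
\[
\Big\|x^*-\int W(h)B(h)x^*\,\theta(h)\,dh\Big\|\le3\delta.
\]
The functional $y^*=R_m^*B(h)x^*$ has norm at most $4$. By \eqref{first}
and \eqref{choiceP},
\[
\|W(h)y^*-Ty^*\|\le\|W(h)y^*-P^*Ty^*\|+\|P^*Ty^*-Ty^*\|
\le8\delta+4\lambda\delta.
\]
Since $KT=0$, these two estimates give
\[
\Big\|K|_F-\int KW(h)(I-R_m^*)B(h)\,\theta(h)\,dh\Big\|
\le(11+4\lambda)\delta.
\]
Each operator $KW(h)(I-R_m^*)B(h)$ belongs to $8\lambda\mathcal S_m$, so
the integral belongs to $8\lambda\conv\mathcal S_m$. As $\delta$ is
arbitrary, the proof is complete.
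\end{proof}

We conclude with Pe\l czy\'nski's decomposition method.

\begin{proof}[Proof of Theorem \ref{rigid}]
Assume first that $Y$ is a subspace of $c_0$. By Proposition \ref{left},
$Y^*$ is isomorphic to a complemented subspace of $X^*$. So $Y^*$ has the
AP, and $Y$ has the MAP. Let $N=\ker S$, and let $\Pi=I-TS$ be the
projection onto $N$ along $TY^*$. We have $\|\Pi\|\le2\lambda$, and
$x^*\mapsto(Sx^*,\Pi x^*)$ shows that
\begin{equation}\label{split}
d_{BM}(X^*,Y^*\oplus_1N)\le3\lambda^2.
\end{equation}

We now show that $Y^*$ contains a complemented copy of $\ell_1(N)$, the
$\ell_1$-sum of a sequence of copies of $N$. Let $\delta>0$ and
$F_n=(\Delta_n^X)^*X^*$. With $P_l$ as in the last proof, choose $l_n$
such that $K_n=P_{l_n}^*\Pi$ satisfies $\|(K_n-\Pi)|_{F_n}\|\le\delta$,
and put $H_n=K_nX^*$. Then $\|K_n\|\le4\lambda$ and $K_nT=0$, so by Lemma
\ref{key}
\[
K_n|_{F_n}\in32\lambda^2\,\mathcal R(F_n,H_n).
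\]
Repeat each of these operators infinitely many times, and let
\[
M=\bigoplus_{n,k}K_n|_{F_n}:
\Big(\sum_{n,k}F_n\Big)_{\ell_1}\longrightarrow
\Big(\sum_{n,k}H_n\Big)_{\ell_1}.
\]
Lemma \ref{hump} gives a factorization $UV$ through $Y^*$ with
$\|V\|\le1$, $\|U\|\le64\lambda^2$ and $\|UV-M\|\le96\lambda^2\delta$.
Define $\alpha$ from $\ell_1(N)$ to the domain of $M$, and $\beta$ from
the target of $M$ to $\ell_1(N)$, by
\[
\alpha((\nu_k)_k)=\big((\Delta_n^X)^*\nu_k\big)_{n,k},\qquad
\beta((h_{n,k})_{n,k})=\Big(\Pi\sum_nh_{n,k}\Big)_k.
\]
Then $\|\beta\|\le2\lambda$. By \eqref{partition}, $\|\alpha\|\le2$ and
$\|\beta M\alpha-I\|\le4\lambda\delta$. For small $\delta$ we thus have
$\|\beta UV\alpha-I\|\le1/2$. The operators
\[
a=V\alpha:\ell_1(N)\to Y^*,\qquad
b=(\beta UV\alpha)^{-1}\beta U:Y^*\to\ell_1(N)
\]
satisfy $ba=I$, $\|a\|\le2$ and $\|b\|\le256\lambda^3$.

Let $s:N\oplus_1\ell_1(N)\to\ell_1(N)$ be the onto isometry which inserts
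a new first coordinate. The map
\[
(y^*,\nu)\longmapsto(I-ab)y^*+a\,s(\nu,by^*)
\]
is an isomorphism from $Y^*\oplus_1N$ onto $Y^*$. Its inverse sends $z^*$
to $((I-ab)z^*+a\xi,\nu)$, where $(\nu,\xi)=s^{-1}bz^*$. Both maps have
norm at most an absolute multiple of $\lambda^3$. With \eqref{split} and
Theorem \ref{predual} we get
\[
d_{BM}(X,Y)=d_{BM}(X^*,Y^*)\le C_0\lambda^8,
\]
where $C_0$ is absolute.

In the general case, Theorem \ref{embed} gives an isomorphism of
distortion at most $2\lambda$ from $Y$ onto a subspace $Y_1$ of $c_0$.
Composing it with $f$, we obtain a local $2\lambda^2$-isomorphism from
$X$ to $Y_1$. Hence $d_{BM}(X,Y)\le2\lambda\,C_0(2\lambda^2)^8$.
\end{proof}

\section{QUANTITATIVE RESULTS. ADDITIONAL REMARKS}

When the distortion is less than $2$, the good point can be chosen so
that $T$ is onto. No approximation property is needed for this.

\begin{Thm}\label{small}
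Let $X$ be a subspace of $c_0$, and assume that there is a local
$\lambda$-isomorphism from $X$ to a Banach space $Y$, with $\lambda<2$.

\noindent (i) We have $d_{BM}(X^*,Y^*)\le\lambda$.

\noindent (ii) If $X$ has the MAP, then $d_{BM}(X,Y)\le\lambda^3$. If
moreover $Y$ is a subspace of $c_0$, then $d_{BM}(X,Y)\le\lambda$.
\end{Thm}

\begin{proof}
(i) We first find a good point at which
\begin{equation}\label{below}
\|T^*x\|\ge\|x\|\qquad(x\in X).
\end{equation}
This is the lower estimate for weak$^*$ derivatives from [H-M], but we
have to obtain it at a good point. For $x\in X$ and $\eps>0$, the set of
$\gamma\in\Gamma(X)$ such that $\sup_t\|cD_j\gamma(t)-x\|<\eps$ for some
$j$ and some $c>0$ is open and dense ([L-P], Lemma 2.2). So we can choose
$\gamma$ with range in $\Omega$ such that $\gamma(t)$ is good for almost
every $t$, and such that for every $t$ the multiples of the vectors
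$D_j\gamma(t)$, $j\in\N$, are dense in $X$.

Let $(y_n^*)$ be dense in $B_{Y^*}$. Fix $j$, and let $\kappa$ be the
$C^1$ curve obtained from $\gamma$ by freezing all variables but the
$j$-th. For almost every choice of the frozen variables, $\kappa(s)$ is
good for almost every $s$, and at these points
\[
m(s):=\sup_n|(y_n^*\circ f\circ\kappa)'(s)|=\|T_{\kappa(s)}^*\kappa'(s)\|.
\]
For $s<s'$ we have
\[
\|\kappa(s')-\kappa(s)\|\le\|f(\kappa(s'))-f(\kappa(s))\|
\le\int_s^{s'}m,
\]
and hence $\|\kappa'\|\le m$ almost everywhere. By Fubini's theorem, for
almost every $t$ the point $\gamma(t)$ is good and
$\|T_{\gamma(t)}^*D_j\gamma(t)\|\ge\|D_j\gamma(t)\|$ for all $j$. By
density, $T=T_{\gamma(t)}$ satisfies \eqref{below} for such a $t$.

By Proposition \ref{left}, $\|y^*\|\le\|Ty^*\|\le\lambda\|y^*\|$. Suppose
that $T$ is not onto. Then $T^*u=0$ for some $u\in X^{**}$ of norm one.
Given $\delta>0$, choose $k$ with $\max_{i\le k}|u(i)|>1-\delta$, and let
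$x$ and $\chi$ be given by Lemma \ref{cut}(i). Then
$\|x\|\ge1-2\delta$. Since $|1-2\chi|\le1$, we also have
$\|u-2x\|\le1+2\delta$. Therefore
\[
2(1-2\delta)\le2\|T^*x\|=\|T^*(u-2x)\|\le\lambda(1+2\delta),
\]
which is false for small $\delta$. So $T$ is onto, and (i) follows.

(ii) By (i), $Y^*$ has the AP. If $Y$ is a subspace of $c_0$, we apply
Theorem \ref{predual}. In general, let $Y_1$ be given by Theorem
\ref{embed}. Then
$d_{BM}(X,Y_1)=d_{BM}(X^*,Y_1^*)\le\lambda(\lambda+\eps)$, and so
$d_{BM}(X,Y)\le\lambda(\lambda+\eps)^2$ for every $\eps>0$.
\end{proof}

\begin{Cor}
Let $X$ and $Y$ be subspaces of $c_0$, one of which has the MAP. If
$d_L(X,Y)<2$, then $d_{BM}(X,Y)=d_L(X,Y)$.
\end{Cor}

\begin{Rem}
1) For $X=c_0$, Proposition 3.2 of [G-K-L] bounds $d_{BM}(Y,c_0)$ by a
function $F(\lambda)$ which tends to $1$ as $\lambda\to1$, and whose
existence for large $\lambda$ is shown by contradiction. By Theorems
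\ref{small} and \ref{rigid} one can take $F(\lambda)=\lambda^3$ for
$\lambda<2$ and $F(\lambda)=C\lambda^{17}$ otherwise. The same function
serves for all subspaces of $c_0$ with the MAP.

\medskip
2) Let $X$ be an arbitrary subspace of $c_0$, and let $Y$ be Lipschitz
isomorphic to $X$. By Theorem \ref{embed}, Proposition \ref{left} can be
applied in both directions. Hence each of $X^*$ and $Y^*$ is isomorphic
to a complemented subspace of the other.

\medskip
3) To remove the MAP from Theorem \ref{rigid}, it would not be enough to
show that the duals are isomorphic. This follows from a construction of
Johnson and Schechtman (see [C]). Let $E$ be a subspace of $c_0$ without
the AP, and let $(E_n)$ be an increasing sequence of finite dimensional
subspaces with dense union in $E$. Let $X_1$ be the space of convergent
sequences $(e_n)$ with $e_n\in E_n$, with the supremum norm, and let
$X_2=E\oplus(\sum E_n)_{c_0}$. The limit map from $X_1$ onto $E$ has
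kernel $(\sum E_n)_{c_0}$, so $X_1$ embeds into $c_0$ by Sobczyk's
theorem, as does $X_2$. The limit map has a contractive linear right
inverse on each $E_n$, so $X_1^*$ is isomorphic to $X_2^*$. But $X_1$ has
the AP and $X_2$ does not.
\end{Rem}

\bigskip
\centerline{REFERENCES}
\bigskip

\noindent
[Ba-L] F. BAUDIER, G. LANCIEN, Asymptotic and nonlinear geometries of
Banach spaces and their interactions, arXiv:2512.00817.

\medskip\noindent
[B-L] Y. BENYAMINI, J. LINDENSTRAUSS, Geometric nonlinear functional
analysis, Vol. 1, {\sl Amer. Math. Soc. Colloq. Publ.}, 48 (2000).

\medskip\noindent
[C] P.G. CASAZZA, Approximation properties, in {\sl Handbook of the
geometry of Banach spaces}, Vol. 1, North-Holland (2001), 271-316.

\medskip\noindent
[D] Y. DUTRIEUX, Quotients of $c_0$ and Lipschitz homeomorphisms,
{\sl Houston J. Math.}, 27 (2001), 585-600.

\medskip\noindent
[G-K-L] G. GODEFROY, N.J. KALTON, G. LANCIEN, Subspaces of $c_0(\N)$ and
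Lipschitz isomorphisms, {\sl Geom. Funct. Anal.}, 10 (2000), 798-820.

\medskip\noindent
[G-L-Z] G. GODEFROY, G. LANCIEN, V. ZIZLER, The non-linear geometry of
Banach spaces after Nigel Kalton, {\sl Rocky Mountain J. Math.}, 44
(2014), 1529-1583.

\medskip\noindent
[G-S] G. GODEFROY, P.D. SAPHAR, Duality in spaces of operators and smooth
norms on Banach spaces, {\sl Illinois J. Math.}, 32 (1988), 672-695.

\medskip\noindent
[G] E. GORELIK, The uniform nonequivalence of $L_p$ and $\ell_p$,
{\sl Israel J. Math.}, 87 (1994), 1-8.

\medskip\noindent
[H-W-W] P. HARMAND, D. WERNER, W. WERNER, $M$-ideals in Banach spaces and
Banach algebras, {\sl Lecture Notes in Math.}, 1547, Springer (1993).

\medskip\noindent
[H-M] S. HEINRICH, P. MANKIEWICZ, Applications of ultrapowers to the
uniform and Lipschitz classification of Banach spaces, {\sl Studia
Math.}, 73 (1982), 225-251.

\medskip\noindent
[J-L-S] W.B. JOHNSON, J. LINDENSTRAUSS, G. SCHECHTMAN, Banach spaces
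determined by their uniform structures, {\sl Geom. Funct. Anal.}, 6
(1996), 430-470.

\medskip\noindent
[J-M-S] W.B. JOHNSON, B. MAUREY, G. SCHECHTMAN, Non-linear factorization
of linear operators, {\sl Bull. London Math. Soc.}, 41 (2009), 663-668.

\medskip\noindent
[J-Z] W.B. JOHNSON, M. ZIPPIN, On subspaces of quotients of
$(\sum G_n)_{\ell_p}$ and $(\sum G_n)_{c_0}$, {\sl Israel J. Math.}, 13
(1972), 311-316.

\medskip\noindent
[K1] N.J. KALTON, Spaces of compact operators, {\sl Math. Ann.}, 208
(1974), 267-278.

\medskip\noindent
[K2] N.J. KALTON, Examples of uniformly homeomorphic Banach spaces,
{\sl Israel J. Math.}, 194 (2013), 151-182.

\medskip\noindent
[K-W] N.J. KALTON, D. WERNER, Property $(M)$, $M$-ideals, and almost
isometric structure of Banach spaces, {\sl J. reine angew. Math.}, 461
(1995), 137-178.

\medskip\noindent
[Li] J. LINDENSTRAUSS, On nonlinear projections in Banach spaces,
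{\sl Michigan Math. J.}, 11 (1964), 263-287.

\medskip\noindent
[L-P] J. LINDENSTRAUSS, D. PREISS, On Fr\'echet differentiability of
Lipschitz maps between Banach spaces, {\sl Ann. of Math.}, 157 (2003),
257-288.

\medskip\noindent
[L-T] J. LINDENSTRAUSS, L. TZAFRIRI, Classical Banach spaces I, Springer
(1977).

\medskip\noindent
[O] OPENAI, Lipschitz equivalent separable Banach spaces need not be
linearly isomorphic, {\sl preprint} (September 2026),
github.com/openai/math.

\medskip\noindent
[T] R. TANAKA, Nonisomorphic separable Banach spaces at Lipschitz
distance one, arXiv:2611.06493.

\end{document}
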